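\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}{Definition}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\mm}{\mathfrak m}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}

\title[Stability of Lorenz-like flows and networks]{A stability theorem for sectional hyperbolic flows and their networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

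\begin{abstract}
We show that a weakly coupled network of classical Lorenz systems follows independent typical Lorenz trajectories forever, at most sites and at most times. The coupling is arbitrary and may depend on time, and its admissible strength does not depend on the number of sites. The same holds for every weakly mixing sectional hyperbolic attractor whose splitting is absolutely dominated. For dissipative singular attractors in dimension three we prove the converse: one copy is stable in this sense if and only if it is sectional hyperbolic and weakly mixing, and networks are stable if and only if the domination is also absolute. As corollaries, the entropy of Lorenz networks is extensive, and the physical states of infinite Lorenz lattices have positive space-time entropy.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In 1963 Lorenz \cite{Lo} reduced a model of convection to the equations
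\begin{equation}\label{e.lorenz}
\dot u=10(v-u),\qquad \dot v=28u-v-uw,\qquad \dot w=uv-\tfrac83w .
\end{equation}
Their chaotic attractor was first understood through the geometric models of \cite{ABS,GW}, and its existence was proved by Tucker \cite{T}. It contains an equilibrium, so it is not hyperbolic, and yet it survives all small perturbations. Morales, Pacifico and Pujals \cite{MPP} found the weak form of hyperbolicity behind this robustness. Its version in arbitrary dimension is sectional hyperbolicity \cite{MM}. Pacifico, Yang and Yang \cite{PYY} showed that such flows can be studied through entropy, without cross sections: they are entropy expansive, and volume growth bounds their entropy from below.

Uniform hyperbolicity owes its place in dynamics to its equivalence with stability. The Lorenz attractor seems to have no such theorem. The geometric models are not structurally stable \cite{GW}, and in general their pseudo-orbits cannot be shadowed \cite{K}. What is known is that the physical measure varies continuously with the vector field \cite{AS,BRu,A}. That statement concerns time averages, and it does not compare trajectories over unbounded intervals of time.

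The question is sharper when many copies of the attractor interact. Bunimovich and Sinai \cite{BS} showed that chaos persists in lattices of expanding maps, for a coupling strength independent of the size of the lattice. Their theory was extended to hyperbolic maps \cite{PS} and to piecewise expanding maps \cite{KL}. These methods do not apply to \eqref{e.lorenz}. A product of $N\ge2$ copies has an equilibrium and $N$ zero Lyapunov exponents, so it is not even sectional hyperbolic. Volume expansion is known to survive weak forcing and weak coupling \cite{TS,KKST}, which gives a positive exponent, while stronger coupling can create stable equilibria \cite{JW}. We know of no description of the typical solutions of a weakly coupled Lorenz network that is uniform in its size.

In this paper we answer both questions with one notion of stability. We ask that typical perturbed solutions stay close to typical unperturbed ones for most times, as in the $\bar d$-distance of Ornstein \cite{O}. The idea that this is the statistical counterpart of structural stability is due to Ornstein and Weiss \cite{OW}. We prove that it holds for sectional hyperbolic attractors, that it holds uniformly over networks, and that in dimension three it characterizes sectional hyperbolicity among dissipative, weakly mixing singular attractors.

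We need some definitions. Let $X$ be a $C^2$ vector field on $\RR^d$, with flow $\phi_t$. Only a bounded region will be visited, so we assume that $X$ has compact support; the field \eqref{e.lorenz} is cut off outside a large ball. An \emph{attractor} is a set $\Lambda=\bigcap_{t>0}\phi_t(U)$ which is the $\omega$-limit set of one of its points, where $U$ is bounded and open and $\phi_t(\overline U)\subset U$ for $t>0$. Its \emph{basin} is $\bigcup_{t>0}\phi_{-t}(U)$. For a linear isomorphism $L$ we write $\mm(L)=\|L^{-1}\|^{-1}$.

\begin{definition}
A continuous invariant splitting $E\oplus F$ over $\Lambda$, with both bundles non-zero, is \emph{dominated} if there are $C,\lambda>0$ such that
\[
\|D\phi_t|_{E_y}\|\le Ce^{-\lambda t}\,\mm(D\phi_t|_{F_{y'}})\qquad\text{for all }t>0
\]
whenever $y=y'\in\Lambda$. It is \emph{absolutely dominated} if this holds for all $y,y'\in\Lambda$. The bundle $F$ is \emph{volume expanding} if $|\det D\phi_t|_F|$ grows exponentially, uniformly on $\Lambda$. The attractor is \emph{sectional hyperbolic} if its singularities are hyperbolic and it has a dominated splitting such that $E$ is uniformly contracted, $\dim F\ge2$, and the area of every $2$-plane in $F$ grows at a uniform exponential rate.
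\end{definition}

A sectional hyperbolic attractor carries a unique SRB measure, and Lebesgue almost every point of the basin is generic for it \cite{APPV,LeY,CYZ}.

\begin{definition}
A \emph{network} with $N\ge1$ sites is an equation
\begin{equation}\label{e.network}
\dot x_i=X(x_i)+G_i(t,x_1,\dots,x_N),\qquad 1\le i\le N .
\end{equation}
The \emph{coupling} $G$ and its derivative $D_xG$ are continuous, except for jumps at a discrete set of times. The \emph{strength} of $G$ is
\[
\|G\|=\sup_{t,x}\max\Big\{\max_i|G_i(t,x)|,\ \|D_xG(t,x)\|\Big\},
\]
where the last norm is the Euclidean operator norm on $\RR^{dN}$.
\end{definition}

For $N=1$ this is an arbitrary time-dependent $C^1$ perturbation. For larger $N$ a basic example is $G_i=\eps\sum_ja_{ij}\,b_{ij}(t,x_i,x_j)$, where the rows and columns of $(|a_{ij}|)$ have sum at most one, and the $b_{ij}$ and their two spatial derivatives are bounded by one. Then $\|G\|\le2\eps$ by Schur's test. This covers lattices, graphs of bounded degree, mean-field interactions and non-identical sites. Linear couplings are included after cutting off each variable outside a large ball.

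Write $x(t)$ for the solution of \eqref{e.network} with $x(0)=x$, and for $y\in\Lambda^N$ put
\[
d_T(x,y)=\frac1{NT}\sum_{i=1}^N\int_0^T|x_i(t)-\phi_t(y_i)|\,dt .
\]

\begin{definition}\label{d.stable}
Let $\mu$ be an ergodic probability on $\Lambda$ which is not a point mass. The pair $(\Lambda,\mu)$ is \emph{$N$-stable} if for all $\delta,\kappa>0$ and every compact subset $K$ of the basin there are $\eps,T_0>0$ with the following property. For every coupling of $N$ sites with $\|G\|\le\eps$, and every probability $\rho\le e^{\kappa N}\Leb$ on $K^N$, there is a probability $\PP$ on $K^N\times\Lambda^N$ with marginals $\rho$ and $\mu^{\otimes N}$ such that
\[
\limsup_{T\to\infty}d_T\le\delta\quad\PP\text{-almost surely},\qquad \int d_T\,d\PP\le\delta\quad\text{for all }T\ge T_0 .
\]
The pair is \emph{uniformly stable} if this holds for all $N$, with $\eps$ and $T_0$ independent of $N$.
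\end{definition}

The point $y$ is chosen once and serves for all time. Its coordinates are independent, and their orbits are true orbits of $X$.

\begin{main}\label{m.stable}
Let $\Lambda$ be a sectional hyperbolic attractor whose SRB measure $\mu$ is weakly mixing. Then $(\Lambda,\mu)$ is $1$-stable. If the splitting is absolutely dominated, then $(\Lambda,\mu)$ is uniformly stable.
\end{main}

In the opposite direction no hyperbolicity is assumed.

\begin{main}\label{m.converse}
Let $\Lambda$ be an attractor. If $(\Lambda,\mu)$ is $1$-stable, then $\mu$ is weakly mixing, and $\Lambda$ has a dominated splitting $E\oplus F$ with $F$ volume expanding. If $(\Lambda,\mu)$ is $2$-stable, then it is $1$-stable and such a splitting can be chosen absolutely dominated.
\end{main}

For dissipative singular attractors the two theorems meet. We call $\Lambda$ \emph{dissipative} if $\|\wedge^3D\phi_t(y)\|$ is bounded over $y\in\Lambda$ and $t>0$. This holds when $d=3$ and $\operatorname{div}X\le0$ on $\Lambda$.

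\begin{maincor}\label{mc.iff}
Let $\Lambda$ be a dissipative attractor which contains singularities, all of them hyperbolic.
\begin{enumerate}
\item $(\Lambda,\mu)$ is $1$-stable if and only if $\Lambda$ is sectional hyperbolic, $\mu$ is its SRB measure, and $\mu$ is weakly mixing.
\item In that case, $2$-stability, uniform stability and absolute domination of the sectional hyperbolic splitting are equivalent.
\end{enumerate}
\end{maincor}

Thus stability of two copies already forces uniform stability of all networks. We apply these results to the original equations.

\begin{maincor}\label{mc.lorenz}
The attractor of \eqref{e.lorenz}, with its SRB measure $\mu$, is uniformly stable. Let $h=h_\mu(\phi_1)$. For every $\delta>0$ and every compact subset $K$ of the basin there is $\eps>0$ such that the following holds for all $N$ and all autonomous couplings with $\|G\|\le\eps$. For Lebesgue almost every $x\in K^N$, every weak limit $\nu$ of the empirical measures of $x(t)$ has entropy between $(h-\delta)N$ and $(h+\delta)N$, and the $\nu$-average of the number of positive Lyapunov exponents is at least $(1-\delta)N$.
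\end{maincor}

Finally, let $X$ be the field \eqref{e.lorenz}, let $R$ be a $3\times3$ matrix, and consider the infinite lattice
\begin{equation}\label{e.lattice}
\dot x_i=X(x_i)+\eps\sum_{|j-i|=1}R(x_j-x_i),\qquad i\in\ZZ^k .
\end{equation}
Fix a bounded probability density with compact support in the basin, and draw the $x_i(0)$ independently from it. A \emph{physical state} is a weak limit, as $T\to\infty$, of the law of the field $(x_i(s+t))_{i\in\ZZ^k,\,t\ge0}$ with $s$ uniform in $[0,T]$. For small $\eps$ physical states exist by compactness, and they are stationary in space and time.

\begin{maincor}\label{mc.lattice}
Let $\delta>0$. If $|\eps|$ is small, every physical state of \eqref{e.lattice} has a space-time stationary joining with a field $(y_i(t))$ of independent $\mu$-distributed Lorenz trajectories such that $\EE|x_i(t)-y_i(t)|\le\delta$ for all $i$ and $t$. Its entropy per site and per unit time is at least $h-\delta$.
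\end{maincor}

In particular, the correlation between two different sites is $O(\delta)$ at all distances and all time lags. Weakly coupled Lorenz lattices do not synchronize.

These results have limits. We do not prove that a coupled network has a unique physical measure. For a general network our estimates are averages over the sites. Theorem \ref{m.converse} uses time-periodic perturbations, so it is a counterpart of the time-dependent stability theorem of Franks \cite{F}, and not of the autonomous stability conjecture.

We now explain the role of entropy. In Section \ref{s.stable} we bound the volume of a tube around an array of pseudo-orbits. This is the argument behind the volume lemma of \cite{BR} and the entropy bound of \cite[Theorem C]{PYY}; for a single system it leads to the results of \cite{CCE,CYZ} on empirical measures and large deviations. The point here is that the tube can be measured in the maximum norm and the cones in the Euclidean norm. The loss is then small per site and per unit time, and neither the equilibria nor the neutral directions need separate treatment. The entropy expansiveness of \cite{PYY} and the entropy formula turn this bound into a comparison between the whole network and an independent process. A sequential coupling, in the manner of Ornstein \cite{O} and Marton \cite{Ma}, then produces $\PP$.

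In Section \ref{s.converse} we prove Theorem \ref{m.converse}, by applying the mechanism of \cite{BDP,BGV} for creating sinks along pseudo-orbits. The corollaries are proved at the end of that section.

\section{Preliminaries}\label{s.prelim}

Throughout, $f=\phi_1$. The letter $C$ denotes constants depending only on $X$ and $\Lambda$.

\subsection{Dominated splitting}
We use the following facts from \cite[Appendix B]{BDV}. Along a full orbit, a dominated splitting with given dimensions is unique. If splittings of fixed dimensions are dominated with uniform constants along all orbits of a compact invariant set, then they are continuous. Every compact invariant set has a finest dominated splitting, possibly with a single bundle. By uniqueness, a dominated splitting for $f$ is invariant under the flow and dominated for it.

A splitting is \emph{$\ell$-dominated} for a sequence of linear maps if it is invariant and every product of $\ell$ consecutive maps has norm on the first bundle at most half its conorm on the second. The next result is due to Bonatti, Gourmelon and Vivier \cite{BGV}; see also \cite{BB}.

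\begin{lemma}\label{l.bgv}
Given $k$, $C_0$ and $\eps>0$, there are $\ell$ and $\tau_0$ with the following property. Consider a periodic sequence of isomorphisms between $k$-dimensional Euclidean spaces, of period at least $\tau_0$, which together with their inverses have norm at most $C_0$. If it has no $\ell$-dominated splitting, then it has an $\eps$-perturbation of the same period whose Lyapunov exponents are all equal.
\end{lemma}

\subsection{Entropy and pressure}
Given a dominated splitting over $\Lambda$, put
\[
\psi(y)=\log|\det Df|_{F_y}|,
\]
and extend $\psi$ to a continuous function on $\RR^d$ with compact support. Consider the following properties of a flow-invariant probability $\mu$ on $\Lambda$. Here $\nu$ ranges over the $f$-invariant probabilities on $\Lambda$.
\begin{itemize}
\item[(H1)] The function $\nu\mapsto h_\nu(f)$ is upper semi-continuous.
\item[(H2)] We have $h_\nu(f)\le\int\psi\,d\nu$, with equality if and only if $\nu=\mu$.
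\item[(H3)] The system $(f,\mu)$ is isomorphic to a Bernoulli shift of positive entropy.
\end{itemize}

\begin{lemma}\label{l.H}
If $\Lambda$ is a sectional hyperbolic attractor and its SRB measure $\mu$ is weakly mixing, then {\rm(H1)--(H3)} hold.
\end{lemma}

\begin{proof}
The map $f|_\Lambda$ is entropy expansive by \cite[Theorem A]{PYY}, which gives (H1) by \cite{B}.

Let $\nu$ be ergodic for the flow. If it is the point mass at a singularity, then $h_\nu(f)=0<\int\psi\,d\nu$. Otherwise the flow direction gives a zero exponent, which belongs to $F$. The other exponents in $F$ are positive by sectional expansion, and those in $E$ are negative. So $\int\psi\,d\nu$ is the sum of the positive exponents. Ruelle's inequality gives $h_\nu(f)\le\int\psi\,d\nu$. Equality holds exactly when $\nu$ is SRB \cite{LY}, that is, when $\nu=\mu$. By ergodic decomposition (H2) holds for all flow-invariant measures.

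If $\nu$ is only $f$-invariant, then $\bar\nu=\int_0^1(\phi_t)_*\nu\,dt$ has the same entropy. It also gives the same integral to $\psi$, since $\psi\circ\phi_t-\psi$ is a coboundary. Weak mixing makes $\mu$ ergodic for $f$, so $\bar\nu=\mu$ forces $\nu=\mu$. This proves (H2).

Luo and Yang \cite{LuY} proved that a weakly mixing hyperbolic SRB measure of a flow, with or without singularities, is Bernoulli. This is (H3).
\end{proof}

This is our only use of the preprint \cite{LuY}. It is not needed for the equations \eqref{e.lorenz}, whose SRB measure is Bernoulli by \cite{LMP}.

\begin{lemma}\label{l.pressure}
Assume {\rm(H1)} and {\rm(H2)}. If $u$ is continuous and $\int u\,d\mu<0$, then for some $s>0$ the topological pressure of $su-\psi$ for $f|_\Lambda$ is negative.
\end{lemma}

\begin{proof}
Otherwise the variational principle and (H1) give $s_n\downarrow0$ and measures $\nu_n$ with
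\[
h_{\nu_n}(f)-\int\psi\,d\nu_n+s_n\int u\,d\nu_n\ge0 .
\]
By (H2), $\int u\,d\nu_n\ge0$. A weak limit $\nu$ satisfies $\int u\,d\nu\ge0$, and $h_\nu(f)\ge\int\psi\,d\nu$ by (H1). Then $\nu=\mu$ by (H2), a contradiction.
\end{proof}

\subsection{Bernoulli coding}\label{ss.coding}
Assume (H3) and put $h=h_\mu(f)$. By Ornstein's theorem \cite{O}, there are a finite alphabet $\cA$ and a Borel map $\alpha:\Lambda\to\cA$ such that the variables $\alpha\circ f^n$, $n\in\ZZ$, are independent and generate the Borel sets modulo $\mu$. Their common law $\pi$ has entropy $h$, and we may assume that all its entries are positive. Let $\Xi:(\cA^\ZZ,\pi^{\otimes\ZZ})\to(\Lambda,\mu)$ be the inverse isomorphism.

There are maps $\Xi_k:\cA^{2k+1}\to\Lambda$ such that
\[
e_k:=\int v_k\,d\mu\longrightarrow0,\qquad\text{where }v_k(y)=\big|y-\Xi_k\big(\alpha(f^{-k}y),\dots,\alpha(f^ky)\big)\big| .
\]
Indeed, take a point of $\Lambda$ nearest to the conditional expectation of $y$ given these $2k+1$ symbols, and use martingale convergence.

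The map $\alpha$ is defined only $\mu$-almost everywhere, so it cannot be evaluated along a perturbed solution. A \emph{$\gamma$-readout} is a Borel map $a:\RR^d\to\cA$ whose set of discontinuities is $\mu$-null and which satisfies $\mu(a\ne\alpha)<\gamma$. Readouts exist for every $\gamma>0$. Choose compact subsets of the fibers of $\alpha$ of total mass greater than $1-\gamma$, enlarge them to disjoint neighborhoods with null boundaries, and use a fixed symbol elsewhere.

\subsection{Elementary estimates for networks}
Let $g_n$ be the map $x(n)\mapsto x(n+1)$ of \eqref{e.network}.

\begin{lemma}\label{l.gronwall}
If $\|G\|\le\eps\le1$, then for all $N$, $n$, $i$ and $0\le t\le1$,
\begin{gather*}
|x_i(n+t)-\phi_t(x_i(n))|\le C\eps,\\
\Big\|Dg_n(x)-\bigoplus_iDf(x_i)\Big\|\le C\eps,\qquad|\det Dg_n|\ge e^{-CN}.
\end{gather*}
\end{lemma}

\begin{proof}
The first bound is Gronwall's inequality at site $i$. It implies that the coefficients $\bigoplus_iDX(x_i(n+t))+D_xG$ and $\bigoplus_iDX(\phi_t(x_i(n)))$ of the two variational equations differ by at most $C\eps$ in operator norm. Both have norm at most $C$. Gronwall's inequality gives the second bound, and Liouville's formula gives the third.
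\end{proof}

\begin{lemma}\label{l.confine}
For every compact subset $K$ of the basin and every $r>0$ there are $m$ and $\eps>0$, independent of $N$, such that if $\|G\|\le\eps$ and $x\in K^N$, then $\dist(x_i(n),\Lambda)<r$ for all $i$ and all $n\ge m$.
\end{lemma}

\begin{proof}
For large $t$ the open set $V=\phi_t(U)$ lies in the $r$-neighborhood of $\Lambda$, and $f(\overline V)\subset V$. Choose $m$ with $f^m(K)\subset V$. Each sequence $(x_i(n))_n$ is a $C\eps$-pseudo-orbit of $f$. For small $\eps$ it is in $V$ at time $m$ and cannot leave $V$ afterwards.
\end{proof}

\section{Uniform stability}\label{s.stable}

We prove the following more general form of Theorem \ref{m.stable}.

\begin{main}\label{m.general}
Let $\Lambda$ be an attractor with a dominated splitting and a measure $\mu$ satisfying {\rm(H1)--(H3)}. If
\begin{equation}\label{e.dom}
\|Df|_{E_y}\|\le\tfrac12\,\mm(Df|_{F_{y'}})
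\end{equation}
for all $y=y'\in\Lambda$, then $(\Lambda,\mu)$ is $1$-stable. If \eqref{e.dom} holds for all $y,y'\in\Lambda$, then $(\Lambda,\mu)$ is uniformly stable.
\end{main}

To deduce Theorem \ref{m.stable}, multiply $X$ by a large constant so that \eqref{e.dom} holds. This affects neither the hypotheses of Theorem \ref{m.stable} nor Definition \ref{d.stable}. Then apply Lemma \ref{l.H}.

\subsection{Structure of the proof}
We treat both cases together. In the first case $N=1$ throughout this section, and in the second $N$ is arbitrary.

Fix $K$ and $\kappa$, and let $\rho\le e^{\kappa N}\Leb$ be a probability on $K^N$. By Lemma \ref{l.confine}, for small $\eps$ all the points $x_i(t)$ lie in a bounded set which contains $\Lambda$ and does not depend on $N$. Let $\Delta\ge1$ bound its diameter. Until the last step $T$ is an integer.

A family of events $\mathcal E_T$ is \emph{negligible} if there are $\eps,c,T_0>0$, independent of $N$, $G$ and $\rho$, such that $\mathcal E_T$ has probability at most $e^{-cNT}$ whenever $\|G\|\le\eps$ and $T\ge T_0$. A finite union of negligible families is negligible. We write $O(N)$ for a quantity bounded by $N$ times a constant which may depend on the parameters already chosen, but not on $N$, $T$, $G$ or $\rho$.

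There are four steps.
\begin{itemize}
\item A tube around an array of points of $\Lambda$ has probability at most about $\exp(-\sum\psi)$ (Lemma \ref{l.tube}).
\item Hence space-time averages are close to their $\mu$-averages, outside negligible events (Proposition \ref{p.ld}).
\item A readout nearly determines the tube. Since $\int\psi\,d\mu=h$, a typical array of symbols is not much more likely than it would be for independent symbols (Proposition \ref{p.likelihood}).
\item Such an array becomes independent after a few symbols are changed (Lemma \ref{l.coupling}). Decoding it gives $y$.
\end{itemize}

\subsection{The volume of a tube}

\begin{lemma}\label{l.tube}
For every $\eta>0$ there are $r\in(0,1)$ and $\eps>0$ with the following property. Fix $m\ge0$. If $\|G\|\le\eps$ and $T>m$, then for every array of points $p_{i,n}\in\Lambda$, indexed by $1\le i\le N$ and $m\le n<T$,
\[
\rho\big\{|x_i(n)-p_{i,n}|<r\text{ for all }i,n\big\}\le\exp\Big(-\sum_{i,n}\psi(p_{i,n})+\eta NT+O(N)\Big).
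\]
The same bound then holds for every smaller $r$.
\end{lemma}

\begin{proof}
We write $\theta$ for quantities which tend to zero with $r$ and $\eps$, independently of $N$, $T$, $G$ and the array. We may assume that the event is not empty. Then $|f(p_{i,n})-p_{i,n+1}|\le C(r+\eps)$.

Put $E_n=\bigoplus_iE_{p_{i,n}}$ and $F_n=\bigoplus_iF_{p_{i,n}}$. The projections $\Pi^E_n$ and $\Pi^F_n$ of this splitting act site by site, so their norms are at most $C$. Let
\[
L_n=\bigoplus_iDf(p_{i,n}),\qquad \hat L_n=\Pi^E_{n+1}L_n\Pi^E_n+\Pi^F_{n+1}L_n\Pi^F_n .
\]
By invariance and uniform continuity of the splitting, $\|L_n-\hat L_n\|\le\theta$. So Lemma \ref{l.gronwall} gives
\begin{equation}\label{e.close}
\|Dg_n-\hat L_n\|\le\theta\quad\text{on the convex set }W_n=\prod_iB(p_{i,n},r).
\end{equation}

\emph{Cones.} Let $\cC_n=\{v:|\Pi^E_nv|\le|\Pi^F_nv|\}$, and let $c_n=\min_i\mm(Df|_{F_{p_{i,n}}})\ge1/C$. If $\|L-\hat L_n\|\le\theta$ and $v\in\cC_n$, then by \eqref{e.dom}
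\[
|\Pi^F_{n+1}Lv|\ge(c_n-C\theta)|\Pi_n^Fv|,\qquad|\Pi^E_{n+1}Lv|\le(\tfrac12c_n+C\theta)|\Pi_n^Fv| .
\]
For $N>1$ the second inequality is where absolute domination is used. When $\theta$ is small, $L$ maps $\cC_n\setminus\{0\}$ into $\cC_{n+1}\setminus\{0\}$.

\emph{Injectivity.} Let $Z\subset W_m$ be the open set of positions at time $m$ whose solutions lie in $W_n$ for $m\le n<T$. Fix an affine plane $P$ parallel to $F_m$, and consider
\[
\Psi=\Pi^F_{T-1}\circ g_{T-2}\circ\dots\circ g_m:Z\cap P\longrightarrow F_{T-1}.
\]
For $z,z'\in W_n$ we have $g_n(z)-g_n(z')=L(z-z')$, where $L$ is the average of $Dg_n$ over the segment from $z'$ to $z$. By \eqref{e.close}, the difference of two distinct solutions starting in $Z\cap P$ stays in $\cC_n\setminus\{0\}$. Hence $\Psi$ is injective. Its image lies in $\Pi^F_{T-1}W_{T-1}$, which is a product of $N$ uniformly bounded sets and has volume at most $C^N$.

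\emph{Jacobian.} Along a solution from $Z\cap P$, the image of $F_m$ at time $n$ is the graph of a map $S_n:F_n\to E_n$ with $\|S_n\|\le1$. Thus $D\Psi$ is the product of the maps
\[
M_n=\Pi^F_{n+1}Dg_n(I+S_n):F_n\to F_{n+1},\qquad m\le n\le T-2 .
\]
Since $\Pi^F_{n+1}\hat L_nS_n=0$, \eqref{e.close} gives $M_n=(I+R_n)\hat L_n|_{F_n}$ with $\|R_n\|\le C\theta$. The map $\hat L_n|_{F_n}$ acts site by site, and its $i$-th block has Jacobian at least $e^{\psi(p_{i,n})-\theta}$. Therefore
\[
|\det M_n|\ge(1-C\theta)^{dN}\exp\sum_i\big(\psi(p_{i,n})-\theta\big)\ge\exp\Big(\sum_i\psi(p_{i,n})-\eta N\Big)
\]
for small $\theta$.

By change of variables, the volume of $Z\cap P$ in $P$ is at most
\[
\exp\Big(-\sum_{i,n}\psi(p_{i,n})+\eta NT+CN\Big).
\]
The orthogonal projection of $W_m$ to $F_m^\perp$ is a product of $N$ balls of radius $r$. So Fubini's theorem gives the same bound for $\Leb(Z)$, with a larger $C$. By Lemma \ref{l.gronwall}, the law of $x(m)$ has density at most $e^{(\kappa+Cm)N}$. The lemma follows.
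\end{proof}

\subsection{Space-time large deviations}

\begin{proposition}\label{p.ld}
Let $u:(\RR^d)^\ell\to\RR$ be a bounded Borel function which is continuous at $\hat y=(y,fy,\dots,f^{\ell-1}y)$ for $\mu$-almost every $y$. If $b>\int u(\hat y)\,d\mu(y)$, then the events
\[
\sum_{i=1}^N\sum_{n=0}^{T-1}u\big(x_i(n),\dots,x_i(n+\ell-1)\big)>bNT
\]
are negligible.
\end{proposition}

\begin{proof}
The functions $z\mapsto\sup_{z'}(u(z')-j|z-z'|)$ are Lipschitz, uniformly bounded and at least $u$. As $j\to\infty$ they converge to $u$ at its points of continuity. So we may assume that $u$ is Lipschitz. By Lemma \ref{l.gronwall}, the summand then differs from $u(\hat y)$, evaluated at $y=x_i(n)$, by at most a constant times $\eps$. After decreasing $b$ slightly we may therefore assume $\ell=1$. Subtracting a constant, we may assume that $b=0$ and $\int u\,d\mu<0$.

Take $s>0$ from Lemma \ref{l.pressure}, and write the pressure of $w=su-\psi$ as $-5\eta$, with $\eta>0$. Take $r$ from Lemma \ref{l.tube}, small enough that $s\Lip(u)r\le\eta$. By the definition of pressure through spanning sets \cite[Chapter 9]{W}, there are $q$ and a finite $(q,r/2)$-spanning set $S\subset\Lambda$ with
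\begin{equation}\label{e.span}
\sum_{z\in S}\exp\sum_{j=0}^{q-1}w(f^jz)\le e^{-4\eta q}.
\end{equation}
A pseudo-orbit of length $q$ which has small enough jumps and starts close enough to $\Lambda$ stays at distance less than $r$ from the orbit of some $z\in S$. By Lemmas \ref{l.gronwall} and \ref{l.confine}, there are $m$ and $\eps$ such that this applies to $x_i(n),\dots,x_i(n+q-1)$ for all $i$ and all $n\ge m$.

Let $M=\lfloor(T-m)/q\rfloor$, and cut $[m,m+Mq)$ into $M$ blocks of length $q$. A choice of one point of $S$ for each site and each block defines an array $p$, made of orbit segments. The tubes of these arrays contain all solutions. On the tube of $p$,
\[
s\sum_i\sum_{n<T}u(x_i(n))\le s\sum_{i,n}u(p_{i,n})+\eta NT+O(N).
\]
Apply Lemma \ref{l.tube} and sum over the arrays. The sum factors over sites and blocks, so \eqref{e.span} gives
\[
\int\exp\Big(s\sum_i\sum_{n<T}u(x_i(n))\Big)d\rho\le e^{2\eta NT+O(N)}e^{-4\eta qNM}\le e^{-2\eta NT+O(N)} .
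\]
For large $T$, independent of $N$, this is at most $e^{-\eta NT}$. Markov's inequality finishes the proof.
\end{proof}

\subsection{Comparison with independent symbols}
Given a $\gamma$-readout $a$, put $A_{i,n}=a(x_i(n))$. Let $A^T=(A_{i,n})_{i\le N,\,0\le n<T}$, and let $Q_T$ be its law under $\rho$. Let $\pi_T$ be the law of an array of the same shape with independent entries of law $\pi$. Define
\[
u_k(z_{-k},\dots,z_k)=\min\big\{\Delta,\ |z_0-\Xi_k(a(z_{-k}),\dots,a(z_k))|\big\}.
\]
Proposition \ref{p.ld} applies to $u_k$, and
\begin{equation}\label{e.uk}
\int u_k(\hat y)\,d\mu\le e_k+(2k+1)\Delta\gamma .
\end{equation}
We write $H(\beta)=-\beta\log\beta-(1-\beta)\log(1-\beta)$.

\begin{proposition}\label{p.likelihood}
For every $\eta>0$ there is $\gamma>0$ such that, for each $\gamma$-readout, the events
\[
Q_T(A^T)>e^{\eta NT}\pi_T(A^T)
\]
are negligible.
\end{proposition}

\begin{proof}
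Put $\xi=\eta/7$. We choose parameters in the following order.
\begin{enumerate}
\item $r$ is given by Lemma \ref{l.tube} for $\xi$, and is so small that $|\psi(z)-\psi(z')|\le\xi$ when $|z-z'|<r$.
\item $S$ is a finite $r/2$-dense subset of $\Lambda$.
\item $\beta\in(0,\frac12)$ satisfies $H(\beta)+\beta\log\#S\le\xi$.
\item $k$ satisfies $e_k<\beta r/2$.
\item $\gamma$ is so small that $(2k+1)\Delta\gamma<\beta r/2$, and that $-\int\log\pi(a(y))\,d\mu<h+\xi$ for every $\gamma$-readout $a$.
\item $m\ge k$ is such that, for small $\eps$, we have $\dist(x_i(n),\Lambda)<r/2$ when $n\ge m$.
\end{enumerate}
Fix a $\gamma$-readout. Let $\Gamma_T$ be the event on which
\begin{gather}
\sum_i\sum_{k\le n<T}u_k\big(x_i(n-k),\dots,x_i(n+k)\big)\le\beta rNT,\label{e.g1}\\
\sum_i\sum_{n<T}\psi(x_i(n))\ge(h-\xi)NT,\label{e.g2}\\
\pi_T(A^T)\ge e^{-(h+\xi)NT}.\label{e.g3}
\end{gather}
Its complement is negligible. To see this, apply Proposition \ref{p.ld} to $u_k$, $-\psi$ and $-\log\pi(a(\cdot))$, using \eqref{e.uk} and $\int\psi\,d\mu=h$.

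Fix an array of symbols $\omega$, and let $x\in\Gamma_T$ have $A^T=\omega$. For $m\le n<T-k$, put
\[
p_{i,n}=\Xi_k(\omega_{i,n-k},\dots,\omega_{i,n+k})
\]
if this point is at distance less than $r$ from $x_i(n)$. Otherwise, let $p_{i,n}$ be a point of $S$ at distance less than $r$ from $x_i(n)$. By \eqref{e.g1}, the second case occurs for at most $\beta NT$ pairs $(i,n)$. So, for fixed $\omega$, the number of arrays $p$ that arise is at most
\[
\sum_{j\le\beta NT}\binom{NT}{j}(\#S)^j\le e^{\xi NT}.
\]
By \eqref{e.g2}, each of them satisfies $\sum\psi(p_{i,n})\ge(h-2\xi)NT-O(N)$. Lemma \ref{l.tube} gives
\[
\rho(\Gamma_T\cap\{A^T=\omega\})\le e^{(-h+4\xi)NT+O(N)} .
\]
If this set is not empty, then $\omega$ satisfies \eqref{e.g3}. Hence, for large $T$ and every $\omega$,
\[
\rho(\Gamma_T\cap\{A^T=\omega\})\le e^{6\xi NT}\pi_T(\omega).
\]
When $Q_T(\omega)>e^{7\xi NT}\pi_T(\omega)$, the right side is at most $e^{-\xi NT}Q_T(\omega)$. Summing over these $\omega$, the event in the statement has probability at most $\rho(\Gamma_T^c)+e^{-\xi NT}$.
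\end{proof}

\subsection{The joining and proof of Theorem \ref{m.general}}
The next lemma is an almost sure form of Marton's coupling \cite{Ma}. It assumes no stationarity.

\begin{lemma}\label{l.coupling}
Let $A_1,A_2,\dots$ be random elements of $\cA$. Let $\mathcal L_J$ be the probability of the observed word $(A_1,\dots,A_J)$, divided by $\prod_{j\le J}\pi(A_j)$. On an extension of the probability space there are independent variables $B_1,B_2,\dots$ of law $\pi$ such that, for all $J$ and all $\beta\in(0,1]$,
\[
\PP\big(\#\{j\le J:A_j\ne B_j\}>\beta J\big)\le\PP\big(\mathcal L_J>e^{\beta^2J/8}\big)+e^{-\beta^2J/16}.
\]
\end{lemma}

\begin{proof}
Let $q_j$ be the conditional law of $A_j$ given $A_1,\dots,A_{j-1}$. Put $R_j=\pi(A_j)/q_j(A_j)$ and $\tau_j=\sum_{\cA}(\pi-q_j)^+$. Using new independent randomness at each step, set $B_j=A_j$ with probability $\min\{1,R_j\}$, and otherwise draw $B_j$ from $(\pi-q_j)^+/\tau_j$.

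Let $\cF_j$ be generated by the $A_l$ and $B_l$ with $l\le j$. Given $\cF_{j-1}$, the law of $A_j$ is still $q_j$, and the law of $B_j$ is $\min\{q_j,\pi\}+(\pi-q_j)^+=\pi$. So the $B_j$ are independent with law $\pi$.

Let $I_j$ be the indicator of $A_j\ne B_j$. Its conditional mean is $\tau_j$, and $R_j<1$ when $I_j=1$. By the Cauchy--Schwarz inequality,
\[
\EE\big[\sqrt{R_j}\mid\cF_{j-1}\big]=\sum_{\cA}\sqrt{\min\{\pi,q_j\}\max\{\pi,q_j\}}\le\sqrt{1-\tau_j^2}\le1-\tfrac12\tau_j^2 .
\]
For $0<s\le1$ we have $e^s-1\le2s$, and therefore
\[
\EE\big[e^{sI_j}\sqrt{R_j}\mid\cF_{j-1}\big]\le1-\tfrac12\tau_j^2+2s\tau_j\le e^{2s^2}.
\]
Since $\prod_{j\le J}R_j=1/\mathcal L_J$, we obtain $\EE\big[e^{s\sum_{j\le J}I_j}\mathcal L_J^{-1/2}\big]\le e^{2s^2J}$. Take $s=\beta/4$. On the event where $\sum I_j>\beta J$ and $\mathcal L_J\le e^{\beta^2J/8}$, the integrand is at least $e^{3\beta^2J/16}$. That event thus has probability at most $e^{-\beta^2J/16}$.
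\end{proof}

\begin{proof}[Proof of Theorem \ref{m.general}]
Let $0<\delta'<1$. Choose $k$ with $e_k<\delta'$, and put $\beta=\delta'/((2k+1)\Delta)$. Take $\gamma$ from Proposition \ref{p.likelihood} for $\eta=\beta^2/8$, with $\gamma<\beta$, and fix a $\gamma$-readout.

List the symbols $A_{i,n}$ in the order $j=nN+i$, and apply Lemma \ref{l.coupling}. This gives independent symbols $B_{i,n}$ for $n\ge0$. Add independent symbols of law $\pi$ for $n<0$, and define
\[
y_i=\Xi\big((B_{i,n})_{n\in\ZZ}\big).
\]
Then $y$ has law $\mu^{\otimes N}$, and $\alpha(f^ny_i)=B_{i,n}$ almost surely. Let $\PP$ be the law of $(x,y)$.

For $n\ge k$, compare both $x_i(n)$ and $f^ny_i$ with the points decoded from their symbols by $\Xi_k$. This gives
\[
|x_i(n)-f^ny_i|\le u_k\big(x_i(n-k),\dots,x_i(n+k)\big)+\Delta\sum_{|l|\le k}\mathbf 1_{\{A_{i,n+l}\ne B_{i,n+l}\}}+v_k(f^ny_i).
\]
Sum over $i$ and over $k\le n<T$, and divide by $NT$.
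\begin{itemize}
\item The first term contributes at most $2\delta'$ outside negligible events, by \eqref{e.uk} and Proposition \ref{p.ld}.
\item The second contributes at most $\Delta(2k+1)\beta(T+k)/T\le2\delta'$ outside negligible events. This follows from Lemma \ref{l.coupling} with $J=N(T+k)$ and Proposition \ref{p.likelihood}.
\item The third has expectation at most $e_k$, and it converges to $e_k$ almost surely by the ergodic theorem.
\end{itemize}
The times $n<k$ add at most $k\Delta/T$. So the average of $|x_i(n)-f^ny_i|$ over $i\le N$ and $n<T$ has expectation at most $6\delta'$ for all $T\ge T_0$. By the Borel--Cantelli lemma, its upper limit is almost surely at most $5\delta'$. Here $\eps$ and $T_0$ do not depend on $N$.

Finally, for $0\le t\le1$, Lemma \ref{l.gronwall} gives
\[
|x_i(n+t)-\phi_{n+t}(y_i)|\le C|x_i(n)-f^ny_i|+C\eps .
\]
Both inequalities of Definition \ref{d.stable} follow, for real $T$, once $\delta'$ and $\eps$ are small compared with $\delta$.
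\end{proof}

\section{Stability implies hyperbolicity}\label{s.converse}

In Sections \ref{ss.mixing}--\ref{ss.B} we apply Definition \ref{d.stable} with $K=\overline U$, and with $\rho$ the normalized Lebesgue measure on $K^N$.

\subsection{Weak mixing}\label{ss.mixing}

\begin{lemma}\label{l.mixing}
If $(\Lambda,\mu)$ is $1$-stable, then Lebesgue almost every point of $U$ is generic for $\mu$, and $\mu$ is weakly mixing.
\end{lemma}

\begin{proof}
Take $G=0$. For almost every $x$, all limit points of the time averages of a Lipschitz function $u$ are within $\delta\Lip(u)$ of $\int u\,d\mu$. Since $\delta$ is arbitrary, the first claim follows.

Suppose that $\zeta$ is an eigenfunction, with $|\zeta|=1$ and $\zeta\circ\phi_t=e^{\mathrm i\omega t}\zeta$ for some $\omega\ne0$. Choose a Lipschitz function $u$ with $\int|u-\zeta|\,d\mu<\frac14$, and $\delta$ with $\delta\Lip(u)<\frac14$. Apply stability, and the ergodic theorem for $|u-\zeta|$. For each small $G$ and almost every $x$, we obtain a number $c$ with $|c|=1$ and
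\[
\limsup_{T\to\infty}\frac1T\int_0^T|u(x(t))-ce^{\mathrm i\omega t}|\,dt<\frac12 .
\]
Use this for $G=0$ and for $G=sX$ with a small $s>0$, at the same point $x$. The two solutions are $\phi_t(x)$ and $\phi_{(1+s)t}(x)$. After a change of variable, we find $c,c'$ of modulus one such that the time average of $|ce^{\mathrm i\omega t}-c'e^{\mathrm i\omega t/(1+s)}|$ is less than $1$. But the frequencies differ, so this average is the mean of $|1-e^{\mathrm it}|$ over a period, which is greater than $1$.
\end{proof}

\subsection{Attracting periodic solutions}
Let $N\in\{1,2\}$ and $\Omega=\Lambda^N$. In this subsection and the next, $X$, $\phi_t$ and $f$ also denote the products of $N$ copies. Let $F$ be the last bundle of the finest dominated splitting over $\Omega$, the one which dominates all the others. Let $E$ be the sum of the other bundles; it may be zero.

\begin{lemma}\label{l.sink}
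If $F$ is not volume expanding, then there are time-periodic couplings of arbitrarily small strength for which \eqref{e.network} has an asymptotically stable periodic solution starting in $\Omega$.
\end{lemma}

\begin{proof}
The set $\Lambda$ is connected. It has a dense set of points which are recurrent for the flow, and hence for its time-one map. So every point of $\Lambda$ lies on closed pseudo-orbits of that map in $\Lambda$, with arbitrarily small jumps. Repeating two such pseudo-orbits up to a common period, the same holds in $\Omega$. Being connected and chain recurrent, $\Omega$ is chain transitive. By compactness, for each $\theta>0$ any two points of $\Omega$ are joined by a $\theta$-dense $\theta$-pseudo-orbit in $\Omega$, of length bounded in terms of $\theta$.

Since $F$ is not volume expanding, for every $n$ there is $y\in\Omega$ with $|\det Df^n|_{F_y}|\le1$. Close up such a segment, with $n$ very large. We obtain a periodic $\theta$-dense $\theta$-pseudo-orbit $(p_n)$ in $\Omega$, of period at least $1/\theta$, on which the average of $\log|\det Df|_F|$ is at most $\theta$. As in Lemma \ref{l.tube}, let
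\[
\hat L_n=\Pi^E_{p_{n+1}}Df(p_n)\Pi^E_{p_n}+\Pi^F_{p_{n+1}}Df(p_n)\Pi^F_{p_n}.
\]
Then $\hat L_n-Df(p_n)\to0$ uniformly as $\theta\to0$.

Fix $\eps>0$, and let $\ell$ be given by Lemma \ref{l.bgv}. For small $\theta$, the sequence $\hat L_n|_F$ has no $\ell$-dominated splitting. Otherwise we would have such splittings, of fixed dimensions, along a sequence $\theta\to0$. Every orbit in $\Omega$ is a pointwise limit of shifts of these pseudo-orbits. Passing to the limit, $F$ would have an $\ell$-dominated splitting of those dimensions along every orbit, against the choice of $F$.

Lemma \ref{l.bgv} now gives an $\eps$-perturbation of $\hat L_n|_F$ whose exponents are all equal. Their common value is determined by the determinant, so it is at most $C\eps$ when $\theta$ is small. Also for small $\theta$, the splitting $E\oplus F$ is dominated for the sequence $\hat L_n$. So the exponents of $\hat L_n|_E$ are below the smallest exponent of $\hat L_n|_F$, which is at most $C\eps$. Keep $\hat L_n$ on $E$, use the perturbation on $F$, and multiply by $e^{-2C\eps}$. This gives a periodic sequence $L_n'$ with only negative exponents, and with $\|L_n'-Df(p_n)\|$ at most a constant times $\eps$.

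It remains to realize these data. For $t=n+s$ with $0\le s<1$, put
\[
z(t)=\phi_s(p_n)+s\,(p_{n+1}-f(p_n)),\qquad M(t)=D\phi_s(p_n)+s\,(L_n'-Df(p_n)).
\]
Let $\chi$ be a fixed smooth function with compact support, equal to $1$ near $0$, and define
\[
G(t,x)=\dot z-X(z)+\chi(x-z)\big(\dot MM^{-1}-DX(z)\big)(x-z).
\]
Then $\|G\|$ is at most a constant times $\eps+\theta$, and $z$ is a periodic solution. Its variational equation has coefficient $\dot MM^{-1}$, so $Dg_n(p_n)=L_n'$. Hence $z$ is asymptotically stable.
\end{proof}

\subsection{Proof of Theorem \ref{m.converse}}\label{ss.B}
By adding an uncoupled second site and then forgetting it, we see that $2$-stability implies $1$-stability. So assume that $(\Lambda,\mu)$ is $N$-stable with $N\in\{1,2\}$. By Lemma \ref{l.mixing}, $\mu$ is weakly mixing. Thus $\mu\otimes\mu$ is ergodic, and for almost every pair $(y,y')$ the time average of $|\phi_t(y)-\phi_t(y')|$ equals
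\[
\delta_0=\iint|y-y'|\,d\mu\,d\mu>0 .
\]

Suppose that $F$ is not volume expanding. Apply stability with $\delta<\delta_0/4$ to a coupling from Lemma \ref{l.sink}. A set of initial conditions of positive $\rho$-measure is attracted to the periodic solution $z$. So, for $y$ in a set of positive $\mu$-measure, the upper time average of $|\phi_t(y)-z_1(t)|$ is at most $2\delta$. Two such orbits are at average distance at most $4\delta<\delta_0$, a contradiction.

Hence $F$ is volume expanding. Moreover $E\ne0$. Otherwise an iterate of $f$ would strictly increase the volume of a small forward invariant neighborhood of $\Omega$. This proves the theorem for $N=1$.

Let $N=2$. The isometry $(v_1,v_2)\mapsto(v_1,-v_2)$ of each tangent space commutes with $Df$. By uniqueness of dominated splittings it preserves $E$ and $F$. Therefore
\[
E=E'\times E'',\qquad F=F'\times F'',\qquad E'\oplus F'=E''\oplus F''=\RR^d .
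\]
The dimensions are constant, because $\Omega$ is connected. The exchange of the two sites also preserves $E\oplus F$. So $\dim F'=\dim F''$, and this number lies strictly between $0$ and $d$.

Along the orbit of $(y_1,y_2)$, the spaces $E'\oplus F'$ form a dominated splitting over the orbit of $y_1$. By uniqueness they depend only on $y_1$. In the same way, $E''\oplus F''$ is this same splitting of $\Lambda$, evaluated at $y_2$. Domination over $\Omega$, applied to the subspaces $E'_{y_1}\times0$ and $0\times F'_{y_2}$, says that this splitting is absolutely dominated. Volume expansion of $F$ at the points $(y,y)$ shows that $F'$ is volume expanding. \qed

\subsection{Proof of the corollaries}

\begin{proof}[Proof of Corollary \ref{mc.iff}]
Theorem \ref{m.stable} gives the sufficiency in both parts. By Theorem \ref{m.converse} and Lemma \ref{l.mixing}, it remains to show that a dominated splitting $E\oplus F$ over $\Lambda$ with $F$ volume expanding is sectional hyperbolic.

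If $\dim F\ge3$, then $\|\wedge^3D\phi_t\|$ grows exponentially, which is excluded.

Suppose $\dim F=1$, and let $\sigma\in\Lambda$ be a singularity. Then $F_\sigma$ is an eigenline, whose eigenvalue is positive and exceeds the real parts of the others. The corresponding strong unstable curve lies in $\Lambda$, since $\Lambda$ is attracting. Take $y\ne\sigma$ on this curve. The direction of $D\phi_{-t}X(y)=X(\phi_{-t}(y))$ tends to $F_\sigma$ as $t\to\infty$. By domination, the backward iterates of a vector outside $F$ approach $E$ in direction. So $X(y)\in F_y$. Then $|X(\phi_t(y))|\to\infty$, which is impossible.

Thus $\dim F=2$, and volume expansion is sectional expansion. The angle between $E$ and $F$ is bounded below. So for every unit vector $v\in E_y$,
\[
|D\phi_tv|\cdot|\det D\phi_t|_{F_y}|\le C\|\wedge^3D\phi_t(y)\| .
\]
The right side is bounded, so $E$ is uniformly contracted.
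\end{proof}

In the remaining proofs, $X$ is the field \eqref{e.lorenz} in its original time unit. We use the following observation. Let $a$ be a readout, and let $x,y$ be random points such that $y$ has law $\mu$ and $\EE|x-y|\le\delta'$. The discontinuities of $a$ form a closed $\mu$-null set. So $\PP(a(x)\ne a(y))$ tends to zero with $\delta'$, uniformly over all such pairs. By Fano's inequality the conditional entropy satisfies
\begin{equation}\label{e.fano}
\mathrm{Ent}\big(a(y)\mid a(x)\big)\le\vartheta(\delta'),\qquad\text{where }\vartheta(\delta')\to0\text{ as }\delta'\to0 .
\end{equation}
By the same inequality, the entropy $h_\mu(f,a)$ of the process $a\circ f^n$ tends to $h$ as $\mu(a\ne\alpha)\to0$.

\begin{proof}[Proof of Corollary \ref{mc.lorenz}]
The attractor is sectional hyperbolic \cite{T,MPP}, and $\mu$ is Bernoulli \cite{LMP}. The divergence is $-41/3$ and $F$ expands area, so $\|D\phi_t|_E\|\le Ce^{-41t/3}$. The only singularity in $\Lambda$ is the origin, where the smaller exponent in $F$ is $-8/3$. For all other ergodic measures it is $0$. The uniform growth rate of a continuous subadditive cocycle is the supremum of its rates over ergodic measures \cite{S}. Hence $\mm(D\phi_t|_F)\ge C^{-1}e^{-3t}$ on $\Lambda$. The splitting is absolutely dominated, and Theorem \ref{m.stable} gives uniform stability.

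Let $\xi>0$, and fix a readout with $h_\mu(f,a)>h-\xi$. Enlarge $K$ so that it has positive volume. Apply uniform stability with a small $\delta'$, and with $\rho$ the normalized Lebesgue measure on $K^N$. Almost surely $y$ is generic for the ergodic measure $\mu^{\otimes N}$. Passing to a subsequence in the empirical measures of the pair $(x,y)$, we obtain an invariant joining of $\nu$ and $\mu^{\otimes N}$ under which $\frac1N\sum_i\EE|x_i-y_i|\le\delta'$. Let $g$ be the time-one map of the network. By \eqref{e.fano}, applied at a uniformly chosen site,
\[
h_\nu(g)\ge Nh_\mu(f,a)-\sum_i\mathrm{Ent}\big(a(y_i)\mid a(x_i)\big)\ge N(h-2\xi)
\]
when $\delta'$ is small.

For a matrix $L$, let $\Sigma(L)$ be the sum of $\log^+$ of its singular values. This is the logarithm of its norm on the full exterior algebra, so it is subadditive. Let $s\in\{0,h/2\}$. The exponents of $\mu$ are $h$, $0$ and a negative number. So we can fix $q$ with
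\[
\frac1q\int\Sigma(e^{-sq}Df^q)\,d\mu\le h-s+\xi
\]
for both values of $s$. The integrand is Lipschitz. By Lemma \ref{l.gronwall}, the singular values of $Dg^q(x)$ and of $\bigoplus_iDf^q(x_i)$ differ by at most a constant times $\eps$, where the constant depends on $q$ but not on $N$. So for small $\delta'$ and $\eps$, the exponents $\lambda_j$ of $\nu$ satisfy
\[
\int\sum_j(\lambda_j-s)^+d\nu\le\frac1q\int\Sigma(e^{-sq}Dg^q)\,d\nu\le N(h-s+2\xi).
\]
With $s=0$, Ruelle's inequality gives $h_\nu(g)\le N(h+2\xi)$. Let $n_+$ be the number of positive exponents. With $s=h/2$, it gives
\[
N(h-2\xi)\le\int\sum_j\lambda_j^+\,d\nu\le N\Big(\frac h2+2\xi\Big)+\frac h2\int n_+\,d\nu .
\]
Thus $\int n_+\,d\nu\ge(1-8\xi/h)N$. Take $\xi$ small in terms of $\delta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{mc.lattice}]
Cut off the coupling outside a large ball at each site. Then \eqref{e.lattice} is a Lipschitz equation in $\ell^\infty(\ZZ^k,\RR^3)$, so its solutions exist and are unique. For small $\eps$, the proof of Lemma \ref{l.confine} shows that our solutions never reach the cutoff. All the fields considered below lie in a space $\mathcal X$ of $\ZZ^k$-indexed families of uniformly bounded, uniformly Lipschitz curves. This space is compact for coordinatewise, locally uniform convergence.

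Apply uniform stability, with $\delta'\le\delta$, to the lattice on $(\ZZ/n\ZZ)^k$. Average the joining over translations and extend it periodically. This gives a translation invariant probability on $\mathcal X\times\mathcal X$ with
\begin{equation}\label{e.limit}
\frac1T\int_0^T\EE|x_0(t)-y_0(t)|\,dt\le\delta'\qquad\text{for all }T\ge T_0 .
\end{equation}
Since $\eps$ and $T_0$ do not depend on $n$, \eqref{e.limit} holds for any weak limit as $n\to\infty$. The first marginal of the limit is carried by solutions of \eqref{e.lattice} and has the prescribed independent initial data. By uniqueness it is the law of our solution. The second marginal is the law of independent stationary Lorenz trajectories.

Average this joining over time shifts, along the sequence which defines the given physical state, and pass to a convergent subsequence. The limit is a space-time stationary joining with $\EE|x_i(t)-y_i(t)|\le\delta'$ for all $i$ and $t$.

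Finally, choose beforehand a readout with $h_\mu(f,a)>h-\delta/2$, and take $\delta'$ with $\vartheta(\delta')<\delta/2$. The field $(a(y_i(n)))_{i,n}$ has entropy $h_\mu(f,a)$ per symbol. By \eqref{e.fano} and subadditivity of conditional entropy, the field $(a(x_i(n)))_{i,n}$ has entropy at least $h-\delta$ per symbol.
\end{proof}

\end{document}
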